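\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bN{\mathbb N}\def\bE{\mathbb E}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bm{\mathbf m}\def\bn{\mathbf n}
\def\bp{\mathbf p}\def\bq{\mathbf q}\def\bs{\mathbf s}\def\bt{\mathbf t}\def\bx{\mathbf x}
\def\balp{{\boldsymbol\alpha}}\def\bgam{{\boldsymbol\gamma}}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cZ{\mathcal Z}\def\fa{\mathfrak a}

\begin{document}
\title[Exceptional sets in multiplicative approximation]{Higher-rank diagonal orbits and exceptional sets in multiplicative diophantine approximation}
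\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Chow and Technau proved that Gallagher's theorem persists when all but one of the $k$ coordinates are fixed, apart from a null set which depends on the inhomogeneous shifts. We show that, at the cost of exactly one logarithm, a single set of dimension zero serves for all shifts. If $(\alpha_1,\dots,\alpha_{k-1})$ has multiplicative exponent one then, for all $\alpha_k$ outside a set of packing dimension zero, the lower limit of $n(\log n)^{k-1}\prod_i\|n\alpha_i-\gamma_i\|$ is bounded uniformly in $\gamma_1,\dots,\gamma_k$. Under the hypothesis of Chow and Technau, the same holds for almost all $\alpha_k$. In the homogeneous case the dimension statement holds on every fibre, and the power of the logarithm is best possible.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results}

Littlewood conjectured that $n\|n\alpha_1\|\cdot\|n\alpha_2\|$ takes arbitrarily small values, for every pair of real numbers. For almost every point of $\bR^k$, Gallagher \cite{Gal} proved that
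\begin{equation}\label{gal}
\liminf_{n\to\infty}n(\log n)^k\|n\alpha_1\|\cdots\|n\alpha_k\|=0.
\end{equation}
Chow and Technau \cite{CT19} showed that $\balp=(\alpha_1,\dots,\alpha_{k-1})$ may be fixed arbitrarily, and that \eqref{gal} then holds for almost all $\alpha_k$.

They deduced this from an inhomogeneous statement. For a real vector $\bx$, let $\omega^\times(\bx)$ be the supremum of those $w$ for which $\prod_i\|nx_i\|<n^{-w}$ has infinitely many solutions $n\in\bN$. Define $\omega^*(\bx)$ likewise from the inequality $\|\bn\cdot\bx\|<|\bn|^{-w}$ in integer vectors $\bn$. Suppose that
\begin{equation}\label{CThyp}
\omega^\times(\balp)<\frac{k-1}{k-2},
\end{equation}
that $\psi$ is decreasing with $\sum_n\psi(n)(\log n)^{k-1}=\infty$, and that $\bgam\in\bR^k$ has $\gamma_k=0$. Their main theorem \cite[Theorem 1.2]{CT19} asserts that
\[
\|n\alpha_1-\gamma_1\|\cdots\|n\alpha_k-\gamma_k\|<\psi(n)
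\]
has infinitely many solutions for almost all $\alpha_k$. They later removed the condition $\gamma_k=0$ \cite{CT24}; see \cite{LTZ} for recent weighted variants. These results show that the exceptional set is null for one shift at a time.

We bound the dimension of the exceptional set, for all shifts at once. Here is the homogeneous consequence. Recall that packing dimension is at least Hausdorff dimension.

\begin{thm}\label{homog}
There is a set $\cZ\subset\bR$ of packing dimension zero such that if $k\ge2$, $\alpha_1,\dots,\alpha_{k-1}\in\bR$ and $\alpha_k\in\bR\setminus\cZ$, then
\[
\liminf_{n\to\infty}n(\log n)^{k-1}\|n\alpha_1\|\cdots\|n\alpha_k\|<\infty.
\]
\end{thm}

For $C>0$, let $\cE_k(C)$ be the set of $\bx\in\bR^k$ for which \emph{there exists} $\bgam\in\bR^k$ such that
\begin{equation}\label{ineq}
\|nx_1-\gamma_1\|\cdots\|nx_k-\gamma_k\|<\frac{C}{n(\log n)^{k-1}}
\end{equation}
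has only finitely many solutions $n\ge2$. Put $\cE(\balp,C)=\{\alpha_k:(\balp,\alpha_k)\in\cE_k(C)\}$. The following is our main result.

\begin{thm}\label{main}
Let $k\ge2$.
\begin{enumerate}[(a)]
\item For every $\rho>0$ there is $C=C(k,\rho)$ such that $\cE(\balp,C)$ has packing dimension at most $\rho$ whenever $\balp\in\bR^{k-1}$ satisfies $\omega^\times(\balp)<1+1/C$.
\item If $\balp\in\bR^{k-1}$ satisfies $\omega^*(\balp)<\infty$, then $\cE(\balp,C)$ has Lebesgue measure zero for some $C$.
\end{enumerate}
\end{thm}

The hypothesis of (b) follows from \eqref{CThyp}, see \cite[\S2]{CT19}. If $\omega^\times(\balp)=1$, as is the case for almost all $\balp$, then (a) gives
\[
\sup_{\bgam\in\bR^k}\ \liminf_{n\to\infty}n(\log n)^{k-1}\|n\alpha_1-\gamma_1\|\cdots\|n\alpha_k-\gamma_k\|<\infty
\]
for all $\alpha_k$ outside a set of packing dimension zero. No diophantine condition is imposed on $(\balp,\alpha_k)$. If one is imposed, then the fibre may vary as well.

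\begin{thm}\label{ambient}
For $k\ge2$ and $\rho>0$ there is $C=C(k,\rho)$ such that the set of $\bx\in\cE_k(C)$ with $\omega^\times(\bx)<1+1/C$ has packing dimension at most $\rho$.
\end{thm}

Theorem \ref{homog} follows at once. A vector for which the lower limit is infinite has multiplicative exponent one and lies in every $\cE_k(C)$. Such vectors therefore form a set of packing dimension zero, and we let $\cZ$ be the set of their last coordinates, over all $k$.

Our theorems do not contain \eqref{gal}, and the loss of a logarithm in the dimension statements cannot be avoided. Badziahin \cite{Bad} for $k=2$, and Fregoli and Kleinbock \cite{FK} in general, showed that
\[
\liminf_{n\to\infty}n(\log n)^{k-1}(\log\log n)\|nx_1\|\cdots\|nx_k\|>0
\]
on a set of full Hausdorff dimension. When $k=2$ this holds even on the fibre over any badly approximable number. Hence Theorems \ref{homog} and \ref{ambient}, and Theorem \ref{main}(a) for $k=2$, become false if the rate is improved by a factor $(\log\log n)^2$.

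The closest earlier work is of two kinds. As regards dimension, Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the exceptions to Littlewood's conjecture have dimension zero, with no logarithmic gain. Badziahin and Velani \cite[\S1.2]{BV} asked for the same with a gain $(\log n)^\lambda$, for $\lambda<1$. Theorem \ref{ambient} reaches the endpoint $\lambda=k-1$ in every dimension, uniformly in the shifts. For $k=2$ this is the rate which Pollington and Velani \cite{PV} obtained on a full-dimensional set of badly approximable pairs.

As regards uniformity, Shapira \cite{Sha} solved a problem of Cassels by showing that almost every pair satisfies the inhomogeneous Littlewood inequality for all shifts. Gorodnik and Vishe \cite{GV} gained a power of the fifth iterated logarithm. On certain planar fibres, Chow and Technau \cite{CTd} gained $\log n/(\log\log n)^{3+\eps}$, uniformly in the second shift.

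\subsection{Techniques}

A set of exceptions of positive dimension supplies exponentially many affine lattices. We record how their reduced bases change under the diagonal group, and pass to a limiting entropy function. This function is submodular, and we show that it is linear to first order at almost every point, with one density for each root.

Bourgain's projection theorem forces all densities to be maximal as soon as the roots of positive density form a connected graph. This is a finitary counterpart of the high entropy method of Einsiedler and Katok \cite{EK}. The use of projection theorems to gain dimension comes from \cite{BFLM}, see also \cite{BH}. We obtain connectedness from the faces of the cone in which the diagonal group acts, so the low entropy method of \cite{EKL} is not needed. An argument modelled on the Abramov--Rokhlin formula then shows that the shifts, however they are chosen, do not lower the densities.

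It remains to find solutions at the exact rate \eqref{ineq}. This is a random covering problem in the spirit of Dvoretzky's, in which the intervals are selected by Bohr sets with random frequencies. Two points matter at the endpoint. We cover greedily, since pairwise independence is too weak. We also use a signed weight which has mean zero along every line through the origin, so that rational and nearly rational shifts need no separate treatment.

\subsection{Open problems}

\subsubsection{Larger exponents}
We do not know whether the Hausdorff dimension of $\cE(\balp,C)$ tends to zero under \eqref{CThyp} alone. Some hypothesis is needed, as rational $\balp$ shows.

\subsubsection{The constant}
Our proof is by compactness, and gives no value for $C(k,\rho)$. It may be that one finite $C$ already gives dimension zero. We do not show that $\cZ$ can be taken to be empty, which would imply Littlewood's conjecture.

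\subsection{Organisation}

Entropy functions are constructed in \S\ref{S2} and differentiated in \S\ref{S3}. After two lemmas on escape of mass in \S\ref{S4}, we find a point of maximal density in \S\ref{S5}. The shifts are treated in \S\ref{S6}. We estimate moments in \S\ref{S7}, and finish the proofs in \S\ref{S8}.

\subsection{Notation}

Throughout, $d=k+1$, and $|\cdot|$ is the supremum norm. Lattices lie in $\bR^d$ and have covolume one. A \emph{grid} $y$ is a translate of a lattice, and $\lambda_1(y)$ is the Euclidean length of a shortest non-zero vector of that lattice. Put
\[
\fa=\{\bt\in\bR^d:t_1+\dots+t_d=0\},\qquad a(\bt)=\mathrm{diag}(e^{t_1},\dots,e^{t_d}),
\]
and $\bb_l=e_l-(1,\dots,1)/d$, where $e_1,\dots,e_d$ is the standard basis. For a set $I$ of indices, $l\notin I$ and $U\in\bR^I$, the linear map $u_l(U)$ replaces $v_l$ by $v_l+\sum_{j\in I}U_jv_j$.

The \emph{roots} are the forms $\chi_{ij}=t_i-t_j$ on $\fa$, with $i\ne j$. They make up a set $\cR$, and $\cR^*=\cR\cup\{t_1,\dots,t_d\}$. As $d\ge3$, no element of $\cR^*$ is a positive multiple of another. For an affine map $g$, write $g_{\chi_{ij}}$ for the $(i,j)$ entry of its linear part, and $g_{t_i}$ for the $i$th coordinate of $g(0)$. Conjugation by $a(\bt)$ multiplies $g_\chi$ by $e^{\chi(\bt)}$. The \emph{support numbers} of a compact set $S\subset\fa$ are $h_\chi(S)=\max_S\chi$. Finally, $x^+=\max(x,0)$.

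\section{Entropy functions}\label{S2}

Let $\cD\subseteq\fa$ be closed and convex. A \emph{system} on $\cD$ is a sequence of pairs $(T,\Omega)$, where $T\to\infty$ and $\Omega$ is a finite non-empty family of grids, called \emph{samples}, such that
\begin{equation}\label{tame}
\lambda_1(a(T\bt)y)\ge e^{-o(T)}\qquad(y\in\Omega,\ \bt\in\cD).
\end{equation}
Terms $o(T)$ are always uniform in the samples, and in $\bt$ from any bounded set. To \emph{refine} a system is to pass to a subsequence, and to subfamilies containing a proportion $e^{-o(T)}$ of the samples.

A \emph{variable} is a function on $\Omega$, one for each term of the sequence. Its level sets are its \emph{classes}. It has \emph{exponent} $\kappa$ if it has at most $e^{\kappa T+o(T)}$ classes, each containing a proportion at most $e^{-\kappa T+o(T)}$ of the samples. Its Shannon entropy for the uniform measure is then $\kappa T+o(T)$. Two variables are \emph{equivalent} if each takes $e^{o(T)}$ values on every class of the other. Exponents are preserved by refinement and by equivalence.

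\begin{lemma}\label{uniform}
\begin{enumerate}[(i)]
\item Given countably many variables, each with $e^{O(T)}$ values, there is a refinement on which they all have exponents.
\item Suppose that $X$ has exponent $\kappa$, and is a function of each of countably many variables $X_i$ with exponents $\kappa_i$. Then one can choose a class of $X$ on which every $X_i$ has exponent $\kappa_i-\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a given variable, discard the values of frequency below $e^{-cT}$, with $c$ so large that we lose a proportion at most $e^{-T}$. Sort the other samples by the integer part of the logarithm of the frequency. Do this for the first $j$ variables, where $j\to\infty$ slowly, and keep the largest part. Then pass to a subsequence on which the integer parts, divided by $T$, converge.

(ii) Take the class of a random sample. For fixed $\eps>0$, it has proportion at least $e^{-(\kappa+\eps)T}$ with probability $1-o(1)$. The expected number of values of $X_i$ on it is at most $e^{(\kappa_i-\kappa)T+o(T)}$. Now use Markov's inequality and a diagonal argument.
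\end{proof}

By \eqref{tame} and Minkowski's second theorem, we can choose \emph{frames}. These are affine maps $\phi_\bt(y)$ taking $\bZ^d$ onto $a(T\bt)y$, such that $\phi_\bt(y)^{\pm1}$ has coefficients of size at most $e^{o(T)}$. Put $\beta_\bt=a(-T\bt)\phi_\bt$. For finite non-empty $S\subset\cD$, define the variable
\[
Y_S=(\beta_\bs^{-1}\beta_\bt)_{\bs,\bt\in S},
\]
and let $X_S$ be the list of the linear parts of these maps. An affine map $g$ is \emph{$S$-small} if its diagonal entries have size at most $e^{o(T)}$ and $|g_\chi|\le e^{-Th_\chi(S)+o(T)}$ for all $\chi\in\cR^*$.

\begin{lemma}\label{bowen}
\begin{enumerate}[(i)]
\item If $Y_S(y)=Y_S(y')$, then $g=\beta_\bt(y')\beta_\bt(y)^{-1}$ does not depend on $\bt\in S$, and is $S$-small.
\item Among the samples which are images of a fixed sample under $S$-small maps, $Y_S$ takes $e^{o(T)}$ values.
\item On a class of $Y_S$, the variable $Y_{S\cup\{\bt\}}$ takes at most $e^{O(rT)+o(T)}$ values, where $r=\max_\chi(\chi(\bt)-h_\chi(S))^+$.
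\end{enumerate}
The same holds for $X_S$, with lattices, linear maps and $\cR$ in place of grids, affine maps and $\cR^*$.
\end{lemma}

\begin{proof}
In (i) the first claim restates the hypothesis. The second holds because $a(T\bt)ga(-T\bt)=\phi_\bt(y')\phi_\bt(y)^{-1}$ for $\bt\in S$. Next, if $y'=gy$ then
\[
N_\bt=\phi_\bt(y')^{-1}a(T\bt)ga(-T\bt)\phi_\bt(y)
\]
preserves $\bZ^d$, and $\beta_\bs(y')^{-1}\beta_\bt(y')=N_\bs\beta_\bs(y)^{-1}\beta_\bt(y)N_\bt^{-1}$. In (ii), each $N_\bs$ has integer coefficients of size $e^{o(T)}$. In (iii), take $g$ from (i). Then $N_\bs$ is the identity for $\bs\in S$, and $N_\bt$ has coefficients of size at most $e^{rT+o(T)}$.
\end{proof}

By (iii) and Lemma \ref{uniform}, we may refine until $X_S$ and $Y_S$ have exponents $K(S)$ and $K^*(S)$ for all finite subsets $S$ of a countable dense subset of $\cD$. We always assume this has been done. By (iii) again, the exponents then exist for all finite $S$, and are unaffected if the points of $S$ move by $o(1)$. By (i) and (ii), they do not depend on the frames. We have:
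\begin{enumerate}
\item[(K1)] $K$ is monotone, and vanishes on singletons.
\item[(K2)] $K(S'\cup R)-K(S')\le K(S\cup R)-K(S)$ whenever $\emptyset\ne S\subseteq S'$.
\item[(K3)] $K(S\cup R)-K(S)\ll\max_{\chi\in\cR}(h_\chi(R)-h_\chi(S))^+$.
\end{enumerate}
Indeed, (K2) is the limit of the inequality $H(X_{S\cup R}\mid X_{S'})\le H(X_{S\cup R}\mid X_S)$ between conditional entropies. For (K3), apply Lemma \ref{bowen}(iii), adding first the at most $|\cR|$ points of $R$ that attain its support numbers.

In particular $K(S)$ depends only on the support numbers of $S$, and this extends $K$ to compact sets. We write $K(\bs,\bt)$ for $K(\{\bs,\bt\})$. The function $K^*$ has the same properties, with $\cR^*$ in place of $\cR$.

\section{Local densities}\label{S3}

\subsection{Differentiation}

\begin{lemma}\label{diff}
Let $\Phi$ be a finite set of non-zero linear forms on a Euclidean space, none a positive multiple of another, such that $\{\bt:\chi(\bt)\le1\ (\chi\in\Phi)\}$ is bounded. Suppose that $K$ satisfies {\rm(K1)--(K3)}, with $\Phi$ in place of $\cR$, on the compact subsets of a convex set $\cD$ with non-empty interior. Then there are bounded measurable functions $\delta_\chi\ge0$ such that, for almost all $\bt\in\cD$,
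\begin{equation}\label{tangent}
\lim_{r\to0^+}r^{-1}K(\bt+rS)=\sum_{\chi\in\Phi}\delta_\chi(\bt)h_\chi(S),
\end{equation}
uniformly for compact $S$ in any bounded region.
\end{lemma}

\begin{proof}
For $h\in\bR^\Phi$, let $P(h)$ be the polytope given by $\chi\le h_\chi$ for all $\chi$. Let $F_\chi(h)$ be the set where $\chi=h_\chi$ and the other inequalities are strict. The set $\cN$ of $h$ for which every $F_\chi(h)$ is non-empty is open and convex, and for $h\in\cN$ the support numbers of $P(h)$ are the $h_\chi$. Moreover, $\cN$ contains the support vector of the sum of any compact set and a Euclidean ball. Write $K(h)=K(P(h))$ when $h\in\cN$ and $P(h)$ lies in the interior of $\cD$.

Fix $\chi$, and write $h=(c,h^*)$ with $c=h_\chi$. If $c<c'$ and $h^*\le\tilde h^*$ coordinatewise, then (K2) gives
\begin{equation}\label{compare}
K(c',\tilde h^*)-K(c,\tilde h^*)\le K(c',h^*)-K(c,h^*)
\end{equation}
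whenever the terms are defined. Outside a null set of $c$, the Lipschitz functions $K(\cdot,h^*)$ with $h^*$ rational are all differentiable where defined. For such $c$, and interior $\bt$ with $\chi(\bt)=c$, put
\[
\delta_\chi(\bt)=\sup\{\partial_cK(c,h^*):h^*\text{ rational},\ \bt\in F_\chi(c,h^*)\}.
\]
Arbitrarily small polytopes occur here, as we see by circumscribing small balls.

Let $\bt$ be a Lebesgue point of $\delta_\chi$, let $(c,h^*),(c',h^*)\in\cN$ with $c<c'$, and put $\kappa_r(x)=r^{-1}K(\bt+rP(x,h^*))$. Applying \eqref{compare}, with $\tilde h^*$ any vector in the definition of $\delta_\chi(\bt)$, gives
\[
\liminf_{r\to0}\,(\kappa_r(c')-\kappa_r(c))\ge(c'-c)\delta_\chi(\bt).
\]
Applying it with small rational polytopes shows, for almost all $x\in[c,c']$, that $\kappa_r'(x)\le\delta_\chi(\bs)$ for every $\bs\in\bt+rF_\chi(x,h^*)$. We average over $\bs$ and integrate in $x$. The facets $F_\chi(x,h^*)$ have volume bounded below, and $\bt$ is a Lebesgue point, so this gives the matching upper bound.

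As $\cN$ is open and connected, for almost all $\bt$ and all $h,h'\in\cN$ we now have
\[
r^{-1}\bigl(K(\bt+rP(h))-K(\bt+rP(h'))\bigr)\to\sum_\chi\delta_\chi(\bt)(h_\chi-h'_\chi).
\]
Let $h$ and $h'$ approach the support vectors of $S$ and $\{0\}$. By (K3) we obtain \eqref{tangent}, with the stated uniformity.
\end{proof}

Interior points satisfying \eqref{tangent} are \emph{regular}. Taking $S$ to be a singleton gives
\begin{equation}\label{balance}
\sum_\chi\delta_\chi(\bt)\chi=0.
\end{equation}
If almost every point of the segment $[\bs,\bs+\ba]$ is regular then, differentiating the Lipschitz function $x\mapsto K(\bs,\bs+x\ba)$ and using (K2), we get
\begin{equation}\label{segment}
K(\bs,\bs+\ba)\le\int_0^1\sum_\chi\delta_\chi(\bs+x\ba)\chi(\ba)^+\,dx.
\end{equation}
For each $\chi$, fix $\bs_\chi$ with $\chi(\bs_\chi)=1$. There is a finite set $S_\chi\ni0$ with $h_\chi(S_\chi)=0$, whose other support numbers are as large as we please. We take them so large that adjoining $\bs_\chi$ changes only $h_\chi$. By (K2), for regular $\bt$ we have
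\begin{equation}\label{increment}
K(S\cup\{\bt+r\bs_\chi\})-K(S)\le r\delta_\chi(\bt)+o(r)\qquad(S\supseteq\bt+rS_\chi).
\end{equation}

To \emph{zoom} at a regular point $\bt$ of a system is to replace each sample $y$ by $a(T\bt)y$, and $T$ by $rT$, where $r\to0$ along the sequence. If $r\to0$ slowly enough then, by a diagonal argument, this is a system on the whole space, and its entropy function is the right hand side of \eqref{tangent}.

\subsection{An application of the projection theorem}

Write $|A|_\delta$ for the $\delta$-covering number of $A$. We use Bourgain's theorem \cite{Bou}, in the form of \cite[Theorem 1]{He}.

\begin{thm}[Bourgain]\label{bourgain}
Given $0<s<2$ and $\kappa>0$, there is $\eps>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit disc with $|A|_\delta\ge\delta^{-s+\eps}$, and let $\mu$ be a probability measure on the set of directions. Suppose that
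\[
|A\cap B|_\delta\le\delta^{-\eps}r^\kappa|A|_\delta,\qquad\mu(B')\le\delta^{-\eps}r^\kappa
\]
for all discs $B$ and arcs $B'$ of radius $r\ge\delta$. Then, for a set of directions of measure at least $1-\delta^\eps$, the orthogonal projection $\pi$ satisfies $|\pi(A')|_\delta\ge\delta^{-s/2-\eps}$ for all $A'\subseteq A$ with $|A'|_\delta\ge\delta^\eps|A|_\delta$.
\end{thm}

\begin{lemma}\label{blocks}
Consider a system on a set with non-empty interior in $\fa$, and let $\delta_{ij}$ be the density of $\chi_{ij}$ at a regular point of $K$. Then $\delta_{ij}\le1$, and `$i=j$ or $\delta_{ij}>0$' is an equivalence relation. If it has only one class, then $\delta_{ij}=1$ for all $i\ne j$.
\end{lemma}

In the last case we call the point \emph{full}.

\begin{proof}
We show that $\delta_{jl}\le1$ and that, for distinct $i,j,l$,
\begin{equation}\label{triple}
\delta_{jl}>0\quad\Longrightarrow\quad\delta_{il}>\delta_{ij}\ \text{ or }\ \delta_{il}=\delta_{ij}\in\{0,1\}.
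\end{equation}
This gives transitivity. By \eqref{balance}, the $\delta_{ij}$ form a circulation, so every edge of positive density lies on a directed cycle, and the relation is symmetric. If there is one class, apply \eqref{triple} also with $j$ and $l$ exchanged to get $\delta_{ij}=1$.

Relabel so that $(i,j,l)=(1,2,3)$, and zoom at the given point. Refine so that the maps $\phi_0(y')\phi_0(y)^{-1}$ tend uniformly to the identity. For $p,q,m\in[0,1]$ with $m\le p+q$, put $h_{12}=p$, $h_{23}=q$, $h_{13}=m$, $h_{aa}=0$, and $h_{ab}=10$ otherwise. These numbers obey the triangle inequality. They are therefore the support numbers of the set consisting of $0$ and the projections to $\fa$ of the vectors $(h_{1b},\dots,h_{db})$. Call this set $S(p,q,m)$, enlarging it to contain $S(0,0,0)$. By Lemma \ref{uniform}(ii), we may restrict to a class of $X_{S(0,0,0)}$ on which $X_{S(p,q,m)}$ has exponent $\delta_{12}p+\delta_{23}q+\delta_{13}m$, for all rational parameters.

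Fix $y_0$ in this class. By Lemma \ref{bowen}(i), the linear part of $\phi_0(y)\phi_0(y_0)^{-1}$ is
\[
D\,(\mathrm{Id}+xE_{12}+\theta E_{23}+zE_{13})+O(e^{-9T}),
\]
where $D$ is diagonal and near the identity, and $E_{ab}$ are the matrix units. The quotient of the unipotent factors for $y'$ and $y$ has entries $x'-x$, $\theta'-\theta$ and $z'-z-\theta(x'-x)$. Put $\delta=e^{-T}$, $\xi=(x,z)$ and $s=\delta_{12}+\delta_{13}$. By Lemma \ref{bowen}, the following variables are equivalent to the corresponding $X_S$.
\[
\begin{array}{lll}
\text{variable}&S&\text{exponent}\\ \hline
\xi\text{ rounded to scale }\delta^p&S(p,0,p)&sp\\
\theta\text{ rounded to scale }\delta^q&S(0,q,0)&\delta_{23}q\\
(\xi,\theta)\text{ rounded to scale }\delta&S(1,1,1)&s+\delta_{23}\\
(\theta,z-\theta x)\text{ rounded to scale }\delta\quad&S(0,1,1)\quad&\delta_{23}+\delta_{13}
\end{array}
\]
The second row gives $\delta_{23}\le1$, and likewise for the other roots. So \eqref{triple} holds if $s\in\{0,2\}$.

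Suppose that $0<s<2$ and $\delta_{23}>0$, and take $\eps$ from Theorem \ref{bourgain} with $\kappa=\min(s,\delta_{23})$. Let $A$ be the union of the $\delta$-squares that contain $\xi$ for a proportion at least $\delta^{s+\eps/2}$ of the samples. Let $\mu$ be the distribution of the direction $(-\theta,1)$, with $\theta$ rounded to scale $\delta$. The first two rows verify the hypotheses of the theorem, and give $|A|_\delta=\delta^{-s+o(1)}$.

A proportion $1-o(1)$ of the samples have $\xi\in A$ and a direction for which the conclusion holds. By the third row, they give at least $\delta^{-s-\delta_{23}+o(1)}$ rounded pairs $(\xi,\theta)$. So at least $\delta^{-\delta_{23}+o(1)}$ of these directions occur with at least $\delta^{\eps/2}|A|_\delta$ squares each. The fourth row now gives $\delta_{13}\ge s/2+\eps$, whence $\delta_{13}>\delta_{12}$.
\end{proof}

\section{Escape of mass}\label{S4}

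The first lemma is a special case of \cite[Theorem 5.2]{KM}. The hypotheses there hold because the Pl\"ucker coordinates of each sublattice are affine functions of $U$.

\begin{lemma}[Kleinbock--Margulis]\label{KMlemma}
Let $g\in\mathrm{SL}_d(\bR)$, let $\Lambda$ be a lattice, and let $0<\lambda\le1$. If $\lambda_1(gu_l(U)\Lambda)\ge\lambda$ for some $U\in[-2,2]^I$, then the set of $U\in[-2,2]^I$ with $\lambda_1(gu_l(U)\Lambda)<\eps$ has measure $O(\eps\lambda^{-d})$.
\end{lemma}

The second uses a height function of the kind found in \cite{EMM,BQ}. For a primitive subgroup $\Gamma$ of a lattice $\Lambda$, put $\ell(\Gamma)=-\log\mathrm{covol}(\Gamma)$. Let $\Delta(\Lambda)\ge0$ be least such that $\ell(\Gamma)\le r(d-r)\Delta(\Lambda)$ for all $r$ and all $\Gamma$ of rank $r$. Then
\[
\lambda_1\ge e^{-d\Delta},\qquad\Delta\ll1+(\log(1/\lambda_1))^+.
\]
Applying $a(\tau\bb_1)$ changes $\Delta$ by at most $\tau$, and applying a bounded unimodular matrix changes it by $O(1)$.

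\begin{lemma}\label{drift}
Let $\tau$ be large and $\Delta(\Lambda)\ge3d^2\tau$. Then
\[
\Delta(a(\tau\bb_1)u_1(U)\Lambda)\le\Delta(\Lambda)-\tau/(2d^3)
\]
for all $U\in[-1,1]^{d-1}$ outside $d-1$ slabs of thickness $O(e^{-\tau/(2d)})$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(\Lambda)$. If $\Gamma\ne\Gamma'$ are primitive of rank $r$, then their intersection and sum have ranks $r\mp j$ with $j\ge1$. By submodularity of the logarithmic covolume,
\[
\ell(\Gamma)+\ell(\Gamma')\le(2r(d-r)-2j^2)\Delta.
\]
So for each $0<r<d$, all but at most one $\Gamma$ have $\ell(\Gamma)\le(r(d-r)-1)\Delta$. The map increases $\ell$ by at most $2\tau$, so their images have $\ell\le r(d-r)(\Delta-\tau)$.

Let $\mathsf w$ be the Pl\"ucker vector of a remaining $\Gamma$. The coordinates of $u_1(U)\mathsf w$ whose index set contains $1$ are affine in $U$, and every coordinate of $\mathsf w$ occurs, up to sign, among their coefficients. Hence one of them exceeds $e^{-\tau/(2d)}\mathrm{covol}(\Gamma)$ in size, outside a slab of the stated thickness. The map $a(\tau\bb_1)$ multiplies it by at least $e^{\tau/d}$, so $\ell(\Gamma)$ drops by at least $\tau/(2d)$.
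\end{proof}

\section{The existence of Haar systems}\label{S5}

A system on $\fa$ is a \emph{Haar system} if, for some constants $\delta^*_\chi$,
\[
K(S)=\sum_{\chi\in\cR}h_\chi(S),\qquad K^*(S)=\sum_{\chi\in\cR^*}\delta^*_\chi h_\chi(S).
\]
If the full points of a system have positive measure, then one of them is regular for $K^*$, and zooming there gives a Haar system.

For $\bx,\bgam\in\bR^k$, define the grid
\[
y(\bx,\bgam)=\{(nx_1+a_1-\gamma_1,\dots,nx_k+a_k-\gamma_k,n):n,a_1,\dots,a_k\in\bZ\}.
\]
Its lattice is $u_\bx\bZ^d$, where $u_\bx$ is the identity matrix with last column replaced by $(\bx,1)$. From now on, the free coordinate on a fibre is $x_1$. Put
\[
\cC=\{\bt\in\fa:t_1,\dots,t_k\ge0\},\qquad\cC_\kappa=\{\bt\in\cC:t_2,\dots,t_k\le\kappa t_1\}.
\]

\begin{prop}\label{haar}
Let $\rho,\kappa>0$. Consider a sequence $(T,\Omega)$, where $\Omega$ consists of at least $e^{\rho T}$ grids $y(\bx,\bgam)$ with $\bx\in[0,1]^k$, whose coordinates $x_1$ are $e^{-T}$-separated. Assume one of the following.
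\begin{enumerate}[(A)]
\item It is a system on $\cC$.
\item It is a system on $\cC_\kappa$, and $x_2,\dots,x_k$ are constant on each $\Omega$.
\item It is a system on $\cC\cap\{t_1=0\}$, and $x_2,\dots,x_k$ are constant on each $\Omega$.
\end{enumerate}
Then, after refinement, the grids $a(T\bt_*)y$ form a Haar system with scale $W$ in place of $T$. Here $\bt_*$ converges to a point with negative last coordinate, and $W/T\to0$ as slowly as we please.
\end{prop}

We take $u_\bx$ as the linear part of the frame at $0$. If $0\in S$, then the linear map in Lemma \ref{bowen}(i) is $u_{\bx'-\bx}$. Hence $X_{\{0,\bt\}}$ is injective when $t_1-t_d>1$, and
\begin{equation}\label{positive}
K(0,\bt)\ge\rho\qquad(t_1-t_d>1).
\end{equation}

\subsection{Cases (A) and (B)}

We prove by induction on $k$ that, after refinement, the full points have positive measure. Only lattices are involved.

Let $\cF$ be the face $t_k=0$ of the cone. For $\bp\in\cF$, the lattice $a(T\bp)u_\bx\bZ^d$ contains $e_k$, and deleting the $k$th coordinate gives the corresponding lattice for $(x_1,\dots,x_{k-1})$. The latter is generated by vectors of length $e^{o(T)}$, so it satisfies \eqref{tame}. On $\cF$ we use frames consisting of $e_k$ and lifts of the frames of the smaller lattice. Then $K\ge K'$ on $\cF$, where $K'$ is the entropy function of the smaller system.

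\begin{lemma}[Closing]\label{closing}
Let $\bp,\bp'\in\cF$ with $|\bp-\bp'|\le\tau/(4d)$, where $\tau>0$. If $\bq=\bp+\tau\bb_k$ and $\bq'=\bp'+\tau\bb_k$ lie in the cone, then
\[
K(\bp,\bp')\le K(\bp,\bq)+K(\bp',\bq').
\]
\end{lemma}

\begin{proof}
Take two samples, with lattices $\Lambda$ and $\Lambda'$, on which both $X_{\{\bp,\bq\}}$ and $X_{\{\bp',\bq'\}}$ agree. Let $g,g'$ be the two maps from Lemma \ref{bowen}(i). Both take $\Lambda$ to $\Lambda'$ and fix $e_k$. So
\[
A=a(T\bq)(g-g')a(-T\bp)
\]
takes $a(T\bp)\Lambda$ into $a(T\bq)\Lambda'$, and its $k$th column vanishes. For $j\ne k$, the number $q_i-p_j+\tau/d$ equals $p_i-p_j$ if $i\ne k$, and $q_i-q_j$ if $i=k$. The smallness of $g$ and $g'$ therefore gives
\[
|A|\le\exp(-T\tau/d+2T|\bp-\bp'|+o(T)).
\]
By \eqref{tame}, $A$ annihilates the frame at $\bp$. So $g=g'$, which means that $X_{\{\bp,\bp'\}}$ agrees on the two samples.
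\end{proof}

Suppose, for a contradiction, that almost no point is full.

\emph{The case $k=2$.} Use the coordinates $(u,v)=(\chi_{13},\chi_{23})$, in which $\bb_2=(0,1)$. By Lemma \ref{bowen} and the shape of $u_{\bx'-\bx}$, the number $K(S\cup\{0\})$ is a non-decreasing function of $h_{\chi_{13}}(S)$ and $h_{\chi_{23}}(S)$ alone. In case (B) it depends only on the first. By \eqref{positive}, after exchanging the indices $1$ and $2$ in case (A) if necessary, the function $f(u)=K(0,(u,v_0))$ is non-constant along some compact segment in the interior of the cone. So $f'(u)>0$ on a set of positive measure.

For such $u$, and regular $\bt=(u,v)$ with $v<v_0$, apply \eqref{increment} with $\chi=\chi_{13}$ and $S=\{0,(u,v_0)\}\cup(\bt+rS_\chi)$. This gives $\delta_{13}(\bt)\ge f'(u)>0$. Unless $\bt$ is full, all roots involving the index $2$ then have density zero. Let $\bp(u)\in\cF$ be the point with first coordinate $u$. By \eqref{segment}, we have $K(\bp(u),(u,v_0))=0$ for almost all such $u$. Take two of them, $u<u'$, close together. Then (K2) and Lemma \ref{closing} give
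\[
0<f(u')-f(u)\le K(\bp(u),\bp(u'))=0,
\]
which is absurd.

\emph{The case $k\ge3$.} Let $\bp_0\in\cF$ be a full point for $K'$. Call $\chi_{ij}$ horizontal if $i,j\ne k$. Let $H(\bt)$ be the sum of the densities of the horizontal roots, and $V(\bt)$ that of the others. By Lemma \ref{blocks},
\begin{equation}\label{edges}
H+V\le k(k-1)\quad\text{almost everywhere}.
\end{equation}
Let $\cB$ be the Euclidean unit ball of $\fa\cap\{t_k=0\}$. Fix a small $w>0$, let $r\to0$, and use a bar for averages over the cylinder $\bp_0+r(\cB+[0,w]\bb_k)$.

Let $\ba=e_i-e_j$, where $i,j,k$ are distinct. A chord $[\bs,\bs+r\ell\ba]$ of the cylinder is within $rw$ of a parallel chord of its base. By (K3) and the inequality $K\ge K'$,
\[
K(\bs,\bs+r\ell\ba)\ge r\Bigl(\ell\sum_{\chi\text{ horizontal}}\chi(\ba)^+-O(w)-o(1)\Bigr).
\]
Compare this with \eqref{segment}, integrate over the chords, and sum over $\ba$. The sum $\sum_\ba\chi(\ba)^+$ is $2(k-1)$ for horizontal roots and $k-1$ for the others, so
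\[
2\bar H+\bar V\ge2k(k-1)-O(w)-o(1).
\]
With \eqref{edges}, this gives $\bar V\ll w$ for small $r$.

By \eqref{segment}, the mean of $K(\bp,\bp+rw\bb_k)$ over the base is now $O(rw^2)$. So this bound holds simultaneously at two points $\bp$ and $\bp'=\bp+rw(e_1-e_d)/(4d)$ of the base. Lemma \ref{closing} gives $K(\bp,\bp')\ll rw^2$, whereas $K(\bp,\bp')\ge K'(\bp,\bp')\gg rw$. This is a contradiction for small $w$.

\subsection{Case (C)}

On the face $t_1=0$, choose frames as above, with $e_1$ in place of $e_k$, and with the frames of the smaller lattice independent of the sample. The linear maps in Lemma \ref{bowen}(i) then have the form $u_1(\xi)$. So (K3) holds with only the forms $\chi_{1j}$ ($2\le j\le d$), and Lemma \ref{diff} applies within the face. By \eqref{positive} and \eqref{segment}, the densities at some regular point are not all zero. By \eqref{balance}, they have a common value $\eta>0$. Zoom at this point, and call the new scale $T$ again. We have a system on $\fa\cap\{t_1=0\}$, with $K(S)=\eta\sum_jh_{\chi_{1j}}(S)$.

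Fix $\bp$ in this hyperplane. The lattice of $a(T\bp)y$ has a frame $u_1(\xi)\phi$, where $\phi$ does not depend on $y$, and $\xi=\xi(y)\in\bR^{d-1}$. For $r_2,\dots,r_d\ge0$, round each $\xi_j$ to scale $e^{-r_jT}$. By Lemma \ref{bowen}, applied to $\bp$ and the vertices of the simplex $\bp+\{\chi_{1j}\le r_j\}$,
\begin{equation}\label{boxes}
\text{this variable has exponent }\eta(r_2+\dots+r_d).
\end{equation}

We claim that \eqref{tame} extends to the half-space $t_1\ge0$, after refinement. Fix $\tau>0$ and an integer $i\ge0$, and let $\Delta_i$ be the value of $\Delta$ on the lattice of $a(T\bp+i\tau T\bb_1)y$. Divide $\xi$-space into cubes of side $e^{-i\tau T}$, and these into subcubes of relative side about $e^{-\tau T/(2d)}$. By Lemma \ref{drift},
\begin{equation}\label{noescape}
\Delta_{i+1}\le\max(\Delta_i,4d^2\tau T),
\end{equation}
unless $\xi$ lies in one of $d-1$ slabs in its cube. For each slab there is a coordinate direction in which every column of subcubes meets the slab $O(1)$ times. By \eqref{boxes}, the exponent of the column containing $\xi$ is smaller, by $\eta\tau/(2d)$, than that of the subcube. So \eqref{noescape} fails for a proportion $o(1)$ of the samples. As $\Delta_0=o(T)$, a diagonal argument over $i$ and rational $\bp,\tau$ proves the claim.

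Now take $\bp=0$. For the system on the half-space, Lemma \ref{bowen} and \eqref{boxes} give $K(S)=\eta\sum_jh_{\chi_{1j}}(S)$ whenever $0\in S$. By \eqref{increment}, we have $\delta_{1j}\ge\eta$ for all $j$, at each regular point where all the $\chi_{1j}$ are positive. These points are full. This completes the proof of Proposition \ref{haar}.

\section{Shifts and porous sets}\label{S6}

In this section $(W,\Omega)$ is a Haar system. Two grids are \emph{close} if one is the image of the other under an affine map $g$ such that $a(\bt)ga(-\bt)$ is within $e^{-\sqrt W}$ of the identity for all $|\bt|\le W$. Fix $l$ and a non-empty set $I\not\ni l$ of indices, and put
\[
y^\bt(U)=a(-\bt)u_l(U)a(\bt)y\qquad(U\in\bR^I).
\]

\begin{lemma}[Saturation]\label{saturation}
Let $|\bt_0|\le W$. Along a subsequence, there are a sample $y$ and an $e^{-4W}/2$-separated set of $e^{4|I|W-o(W)}$ points $U\in[-\frac12,\frac12]^I$ for which $y^{\bt_0}(U)$ is close to a sample.
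\end{lemma}

\begin{proof}
Write $\delta^*_{ij}$ for the coefficient of $\chi_{ij}$ in $K^*$. We first show that
\begin{equation}\label{AR}
\delta^*_{ij}+\delta^*_{ji}\ge2.
\end{equation}
The function $F=K^*-K=\sum_\chi f_\chi h_\chi$ is translation invariant, and is the limit of $H(Y_S\mid X_S)/W$. Hence $F(S\cup S')\le F(S)+F(S')$ when $S$ meets $S'$. Apply this to the vertices of a long path whose steps are alternately $\ba$ and $\ba'$. In the limit we obtain
\[
\sum_\chi f_\chi\bigl(\chi(\ba)^++\chi(\ba')^+-\chi(\ba+\ba')^+\bigr)\ge0.
\]
Choose a point at which $\pm\chi_{ij}$ are the only forms in $\cR^*$ that vanish, and take $\ba,\ba'$ near it with $\chi_{ij}(\ba)=-\chi_{ij}(\ba')>0$. This gives \eqref{AR}.

We may suppose that $\bt_0/W$ converges. The grids $a(\bt_0)y$ again form a Haar system, so it suffices to treat $\bt_0=0$, with closeness required for $|\bt|\le2W$. Write $\phi=\phi_0$, and refine so that all maps $\phi(y')\phi(y)^{-1}$ are within $e^{-2\sqrt W}$ of the identity.

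For a root $\chi=\chi_{ij}$, put $S=4S_\chi$ and $S^+=S\cup\{4\bs_\chi\}$, arranging that $h_{\chi'}(S)\ge11$ for all $\chi'\in\cR^*\setminus\{\chi\}$. At least half of the samples lie in classes of $Y_S$ that meet at least $e^{4\delta^*_{ij}W-o(W)}$ classes of $Y_{S^+}$. Call these classes large. For $y,y'$ in the same class of $Y_S$, Lemma \ref{bowen}(i) gives
\begin{equation}\label{move}
\phi(y')\phi(y)^{-1}=D(\mathrm{Id}+sE_{ij})+O(e^{-10W})
\end{equation}
as affine maps, where $D$ is diagonal and $D-\mathrm{Id},\,s\ll e^{-2\sqrt W}$. Fix $y$ in a large class. By Lemma \ref{bowen}(ii), the $y'$ with $s$ in a given interval of length $e^{-4W}$ lie in $e^{o(W)}$ classes of $Y_{S^+}$. So $s$ takes at least $e^{4\delta^*_{ij}W-o(W)}$ values that are $e^{-4W}$-separated. In particular $\delta^*_{ij}\le1$, and \eqref{AR} gives $\delta^*_{ij}=1$.

This reasoning applies within every refinement. Let $I=\{j_1,\dots,j_r\}$ and $\Omega_0=\Omega$, and let $\Omega_i$ be the union of the large classes of $\Omega_{i-1}$ for the root $\chi_{lj_i}$. From $y\in\Omega_r$ we move by \eqref{move} to $e^{4W-o(W)}$ samples of $\Omega_{r-1}$, from each of these to as many samples of $\Omega_{r-2}$, and so on. Each composite has the form $Du_l(U)+O(e^{-10W})$. Moving the diagonal factors to the left multiplies each parameter $s$ by a factor $1+o(1)$ that depends only on the earlier moves. The points $U$ are therefore separated as claimed.
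\end{proof}

Fix $\sigma>0$, and let $\Theta$ be an integer with $\log\Theta\asymp\log W$. Divide $[-\frac12,\frac12]^I$ into subcubes of side $1/\Theta$. A set $E$ of grids is \emph{porous at $\bt$} if, for every grid $y$, at most a proportion $W^{-\sigma}$ of the subcubes contain a point $U$ for which $y^\bt(U)$ is close to a member of $E$.

\begin{lemma}[Porosity]\label{porosity}
Suppose that the points $\bt_j=\bt_0+j(\log\Theta)\bb_l$, for $0\le j<J$, satisfy $|\bt_j|\le W$, and that $E_j$ is porous at $\bt_j$. Then, for fixed $\theta,A>0$, the proportion of samples lying in at least $\theta W/\log W$ of the $E_j$ is $O(W^{-A})$.
\end{lemma}

\begin{proof}
Otherwise these samples form a refinement, which is a Haar system. Take $y$ from Lemma \ref{saturation}, applied to that system. As $\Theta^J\le e^{4W}$, a proportion $e^{-o(W)}$ of the cubes of side $\Theta^{-J}$ contain a point $U$ with $y^{\bt_0}(U)$ close to one of these samples.

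On the other hand, if $U_0$ is the centre of a cube of side $\Theta^{-j}$ then
\[
y^{\bt_0}(U_0+\Theta^{-j}U)=(y^{\bt_0}(U_0))^{\bt_j}(U).
\]
So each condition of closeness to $E_j$ costs a factor $W^{-\sigma}$ at the corresponding subdivision. Summing over the possible sets of indices, the proportion is at most $2^Je^{-\sigma\theta W}$. Since $J=o(W)$, this is a contradiction.
\end{proof}

The points and sets may depend arbitrarily on $W$, so the lemma applies to $W^{O(1)}$ progressions at once.

\section{Random Bohr sets}\label{S7}

Let $W$ be large, and put $w=\lfloor W^{1/(6d^3)}\rfloor$. Let $Q,N,B$ be fixed integer powers of $w$. Their exponents are chosen in this order, each sufficiently large in terms of $d$ and its predecessor. Put $\varphi(x)=\min(1,(2-|x|)^+)$. For $v_2,\dots,v_d>0$, define
\begin{align*}
\Psi_1(v)&=\varphi(W^{d-2}v_1\cdots v_d)\prod_{i=2}^d\varphi(\log_Qv_i-3),\\
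\Psi_2(v)&=\varphi(2W^{d-2}v_1\cdots v_d)\prod_{i=2}^d\varphi(4\log_Qv_i-12),\qquad\Psi_3(v)=\Psi_2(2v),
\end{align*}
and extend these functions by zero. They have Lipschitz constants $Q^{O(1)}$, and $\Psi_1=1$ on the supports of $\Psi_2$ and $\Psi_3$. Moreover
\begin{equation}\label{mu}
\mu:=\int\Psi_1\asymp W^{2-d}(\log W)^{d-1},\qquad\int(\Psi_2-2\Psi_3)=(1-2^{1-d})\int\Psi_2\gg\mu.
\end{equation}
Let $u(s)$ replace $v_1$ by $v_1+sv_d$. For a grid $y$ and $s\in[-1,1]$, put
\begin{gather*}
f_\nu^y(s)=\sum_{v\in y}\Psi_\nu(u(s)v),\qquad g^y(s)=\max_{v\in y}\Psi_1(u(s)v),\\
p_{ij}^y(s)=\sum_{v,v'\in y}\Psi_1(u(s)v)\Psi_1(u(s)v')\bigl(1-\varphi(\sqrt N(v_iv'_j-v_jv'_i))\bigr).
\end{gather*}
Integrals in $s$ are over $[-1,1]$. These functions are \emph{stable}, in the following sense. Moving $y$ by an affine map within $O(1/B)$ of the identity changes $g^y$ by $O(B^{-1/2})$. If $\lambda_1(y)\ge W^{-2}$ then the same is true of $f_\nu^y$ and $p^y_{ij}$, since the sums have $Q^{O(1)}$ non-zero terms.

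\begin{lemma}[Multiplicities]\label{mult}
If $\lambda_1(y)\ge1/W$ then
\[
f_2^y-2f_3^y\le7d\cdot1_{\{g^y=1\}}+\sum_{i<j}p^y_{ij}.
\]
\end{lemma}

\begin{proof}
Fix $s$, and call $v\in y$ a hit if $\Psi_1(u(s)v)=1$. Only hits contribute to the left hand side, each at most $1$. We are done if there is at most one hit, or if every hit forms, with some other hit, a $2\times2$ minor of size at least $2/\sqrt N$.

Otherwise there are at least two hits, and one of them, $v$, has $|v\wedge v'|\le2/\sqrt N$ for all hits $v'$. So the hits lie within $O(1/\sqrt N)$ of $\bR v$. Any two of their differences have exterior product $O(Q^5/\sqrt N)$, whereas independent lattice vectors have exterior product $\gg W^{-2}$. Hence the hits lie on a line. This line meets $y$ in an arithmetic progression, and its distance from the origin is $O(|v\wedge v'|/|v-v'|)=O(W/\sqrt N)$.

Translating the line to the origin changes the sum over the progression by at most $1$. On a line through the origin, $\Psi_2-2\Psi_3$ has integral zero and total variation at most $6d$. Its sum over any arithmetic progression on that line is therefore at most $6d$.
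\end{proof}

Now let $l,i,j$ be distinct, and let $U\in\bR^{\{i,j\}}$ be random with density $\varphi(U_i)\varphi(U_j)/9$. Fix a grid $y$ with $\lambda_1(y)\ge W^{-2}$, and put
\[
b=a((\log B)\bb_l),\qquad y_U=bu_l(U)y.
\]
A point $v\in y$ contributes to our sums for $y_U$ only if $v_l+U_iv_i+U_jv_j$ is very small, which is a Bohr set condition with random frequencies.

\begin{lemma}[Moments]\label{moments}
Let $r\in\{1,2\}$, and let $F$ be a function of $d\times r$ matrices, whose supremum and Lipschitz constant are at most $N$. Suppose that each matrix in its support has norm at most $N$, and that its rows $i,j$ form a matrix with a left inverse of norm at most $N$. Then
\[
\bE\sum_{\mathsf v\in(y_U)^r}F(\mathsf v)=\int F+O(1/N).
\]
\end{lemma}

\begin{proof}
Put $V=B^{1/d}$, so that $b$ multiplies row $l$ by $V^{d-1}$ and the other rows by $V^{-1}$. The left hand side is the sum over $y^r$ of $G(\mathsf v)=\bE F(bu_l(U)\mathsf v)$. This function has integral $\int F$, and is supported on $|\mathsf v|\ll NV$.

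Suppose that $G(\mathsf v)\ne0$ and $|\mathsf v'-\mathsf v|\le N$. Write $p$ for row $l$ of $\mathsf v$, and $q$ for the matrix formed by its rows $i,j$, and similarly for $\mathsf v'$. Then $q$ has a left inverse $q^-$ of norm $O(N/V)$, and
\[
p'+Uq'=p+U'q,\qquad\text{where }U'=U+(p'-p+U(q'-q))q^-.
\]
The affine substitution $U\mapsto U'$ is within $O(N^2/V)$ of the identity. After making it in $G(\mathsf v')$, the integrands in $G(\mathsf v)$ and $G(\mathsf v')$ differ by $O(N^3/V)$. Both vanish unless $|U|\ll1$ and $|p+Uq|\le NV^{1-d}$, which defines a set of measure $O((N^2V^{-d})^r)$. Hence
\[
G(\mathsf v')-G(\mathsf v)\ll N^7V^{-1-dr}.
\]
The lattice of $y$ has a fundamental domain of diameter at most $N$. So the sum of $G$ differs from its integral by $N^{O(1)}/V$.
\end{proof}

\begin{lemma}[Concentration]\label{conc}
\begin{enumerate}[(i)]
\item The probability that $\int p^{y_U}_{ij}>W^{1/4}\mu^2/2$ is $O(W^{-1/4})$.
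\item Suppose that $\{i,j\}=\{1,d\}$, and that $\lambda_1(y_U)\ge W^{-2}$ for some $U\in[-2,2]^2$. Then, for measurable $\psi:[-1,1]\to[0,1]$ and $\nu\in\{1,2,3\}$, the probability that
\[
\Bigl|\int\psi f_\nu^{y_U}-\int\psi\int\Psi_\nu\Bigr|>\mu W^{-d}
\]
is at most $W^{-2d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{moments} gives $\bE\int p_{ij}^{y_U}\le3\mu^2$, and (i) follows.

For (ii), put $F(v)=\int\psi(s)\Psi_\nu(u(s)v)\,ds$ and $F_1(v)=\int\Psi_1(u(s)v)\,ds$, so that $0\le F\le F_1$. Let $\Sigma$ and $\Sigma_1$ be their sums over $y_U$. Let $\cG$ be the event that $\lambda_1(y_U)\ge Q^{-1/(2d)}$. By Lemma \ref{KMlemma}, it fails with probability $O(\vartheta)$, where $\vartheta=W^{2d}Q^{-1/(2d)}$.

On $\cG$, the lattice of $y_U$ has a fundamental domain of diameter $O(Q^{1/2})$. The function $F_1$ is at most
\[
\frac{3W^{2-d}}{v_2\cdots v_{d-1}v_d^2}\prod_{m=2}^d\varphi(\log_Qv_m-3),
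\]
with equality if $|v_1|\le v_d-1$, and it vanishes if $|v_1|\ge v_d+1$. As $v_2,\dots,v_d\ge Q$ on its support, comparison with the integral gives $\Sigma_1=2\mu+O(\mu Q^{-1/2})$ on $\cG$. In the same way, for any $|c|\le2$, the points with $|v_1-cv_d|\le1$ contribute $O(\mu Q^{-1/2})$ to $\Sigma_1$.

By Lemma \ref{moments} we have $\bE\Sigma_1=2\mu+O(1/N)$, so $\bE(\Sigma_11_{\cG^c})\ll\mu\vartheta$. Applying the same lemma to $F$ now gives
\[
\bE(\Sigma1_\cG)\ge\int F-O(\mu\vartheta).
\]
On $\cG$, inserting the factor $1-\varphi(v_1v'_d-v_dv'_1)$ into the double sum $\Sigma^2$ changes it by $O(\mu^2Q^{-1/2})$. The modified sum is non-negative, so Lemma \ref{moments} gives
\[
\bE(\Sigma^21_\cG)\le\Bigl(\int F\Bigr)^2+O(\mu^2\vartheta).
\]
Thus $\bE((\Sigma-\int F)^21_\cG)\ll\mu^2\vartheta$. By Chebyshev's inequality the probability in question is $O(W^{2d}\vartheta)$, and $Q$ is large.
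\end{proof}

\section{An application of the porosity lemma}\label{S8}

\subsection{Solutions in Haar systems}

\begin{prop}\label{cover}
Let $(W,\Omega)$ be a Haar system. For all large $W$ there are $y\in\Omega$, $|\bt|\le W$ and $v\in a(\bt)y$ such that $\Psi_1(v)>0$.
\end{prop}

\begin{proof}
Call a grid \emph{barren} if it has no such $\bt$ and $v$. Suppose that all samples are barren along a subsequence.

Put $M=\lfloor W/(10\log B)\rfloor$. For $\bm\in\bZ^d$, taken modulo $(1,\dots,1)$, let
\[
\bt(\bm)=(\log B)\sum_im_i\bb_i,\qquad y_\bm=a(\bt(\bm))y.
\]
Once $y$ is fixed, we write $f_\nu^\bm,g^\bm,p^\bm_{ij}$ for the functions attached to $y_\bm$. The \emph{cells} are the $\bm$ with $m_d=0$ and $m_1,\dots,m_{d-1}\in\{2,4,\dots,2M\}$. A \emph{wall} is the set of cells with a given value of $m_1$.

For $2\le l\le d-1$, the \emph{$l$-tests} at a cell $\bm$ are the constant $1$, the functions $g^{\bm'}$ for cells $\bm'$ in the same wall with $m'_l<m_l$, and $1-\max g^{\bm'}$, the maximum being over those cells. An empty maximum is zero. The cell $\bm$ is \emph{good} for $y$ if:
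\begin{enumerate}
\item[(G1)] $\lambda_1\ge1/W$ for $y_\bm$, and for $y_{\bm-e_l}$ ($1\le l\le d$);
\item[(G2)] $\int p^\bm_{ij}\le W^{1/4}\mu^2$ for all $i<j$;
\item[(G3)] $|\int\psi f^\bm_\nu-\int\psi\int\Psi_\nu|\le2\mu W^{-d}$ for all $\nu$, all $l$ and all $l$-tests $\psi$.
\end{enumerate}
Let $\theta>0$ be small in terms of $d$. Below, `most' means a proportion $1-o(1)$.

\medskip
\emph{Step 1: heights.} Put $\tau=\log w$. The points $\bt(\bm)$ and $\bt(\bm-e_l)$ lie on $O(M^{d-2})$ progressions $\bt_j=\bt_0+j\tau\bb_1$ in the region $|\bt|\le W$. On one of these, let $\Delta_j$ be the value of $\Delta$ on the lattice of $a(\bt_j)y$. Let $E_j$ be the set of grids for which
\[
\Delta_j\ge4d^2\tau,\qquad\Delta_{j+1}>\Delta_j-\tau/(4d^3).
\]
By Lemma \ref{drift}, this set is porous at $\bt_j$, with $l=1$, $I=\{2,\dots,d\}$ and $\Theta=w$. By Lemma \ref{porosity}, most samples lie in at most $\theta M$ of the $E_j$, on every progression.

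The quantity $\max(\Delta_j,5d^2\tau)$ is initially $o(W)$, by \eqref{tame}. It increases by at most $\tau$ when $y\in E_j$. At other steps it does not increase, and it drops by at least $\tau/(4d^3)$ if $\Delta_j\ge6d^2\tau$. Hence only $O(\theta M)$ indices have $\Delta_j\ge6d^2\tau$. At the others, $\lambda_1\ge w^{-6d^3}\ge1/W$. So for most samples (G1) fails at only $O(\theta M^{d-1})$ cells.

\medskip
\emph{Step 2: good cells.} Fix a pair $i<j$ in (G2), and choose $l\notin I=\{i,j\}$. Alternatively, fix $l$ in (G3), and put $I=\{1,d\}$. Let $E_\bm$ be the set of grids that satisfy (G1) at $\bm$ but violate the chosen condition there. We claim that $E_\bm$ is porous at $\bt=\bt(\bm-e_l)$, with $\Theta=B^2$.

Let $y$ be a grid, and suppose that some $y^\bt(U)$ is close to a member of $E_\bm$. We have
\[
(y^\bt(U))_\bm=bu_l(U)y_{\bm-e_l},
\]
and (G1) gives the hypotheses of Lemma \ref{conc} for the grid $y_{\bm-e_l}$. Varying $U$ within a subcube moves the displayed grid by a map within $O(1/B)$ of the identity. In the case of (G3), each cell $\bm'$ occurring in an $l$-test has
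\[
(y^\bt(U))_{\bm'}=u_l(B^{m'_l-m_l+1}U)y_{\bm'},\qquad m'_l-m_l+1\le-1.
\]
By stability, the $l$-tests of any grid close to $y^\bt(U)$ are therefore within $O(B^{-1/2})$ of those of $y$.

It follows that if $y^\bt(U)$ is close to a member of $E_\bm$, then the whole subcube containing $U$ lies in one of the events of Lemma \ref{conc}, where in part (ii) the function $\psi$ is one of the $O(W^{d-2})$ tests of $y$. This proves the claim.

The cells lie on $O(M^{d-2})$ progressions with step $2e_l$. Apply Lemma \ref{porosity} to each, and combine with Step 1. For most samples, at least three quarters of the cells are good. Call a wall \emph{rich} if at least half of its cells are good. Then
\begin{equation}\label{rich}
\text{most samples have at least $M/2$ rich walls.}
\end{equation}

\medskip
\emph{Step 3: greedy covering.} We show that there is a constant $\sigma>0$ such that, for any grid and any rich wall,
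\begin{equation}\label{covered}
\int\Bigl(1-\max_\bm g^\bm\Bigr)\le2W^{-2\sigma},
\end{equation}
where the maximum is over the wall. Within the wall, put $\psi_c=1-\max_{m_2<c}g^\bm$, and let $n_c\le M^{d-3}$ be the number of good cells with $m_2=c$. Put $H_\bm=\{s:g^\bm(s)=1\}$. Suppose that $\int\psi_c\ge W^{-1/4}$.

The function $\psi_c$ is a $2$-test at each of these $n_c$ cells. So Lemma \ref{mult}, (G2), (G3) and \eqref{mu} give
\[
7d\int_{H_\bm}\psi_c\ge\int\psi_c\int(\Psi_2-2\Psi_3)-6\mu W^{-d}-d^2W^{1/4}\mu^2\gg\mu\int\psi_c.
\]
Any two of these cells can be ordered so that $m'_l<m_l$ for some $3\le l\le d-1$. By (G3) we have $\int g^{\bm'}\le\int f_1^{\bm'}\le3\mu$, and so the measure of $H_\bm\cap H_{\bm'}$ is at most $\int g^{\bm'}f_1^\bm\ll\mu^2$. The total overlap is $O(n_c^2\mu^2)=O(n_c\mu W^{-1/2})$.

As $\psi_{c+2}\le\psi_c$, and $\psi_{c+2}$ vanishes on every $H_\bm$ with $m_2=c$, we obtain
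\[
\int\psi_{c+2}\le(1-c_1n_c\mu)\int\psi_c
\]
for a constant $c_1>0$. Finally, $\mu\sum_cn_c\ge\mu M^{d-2}/2\gg\log W$. This proves \eqref{covered}.

\medskip
\emph{Step 4: conclusion.} Let $E_j$ be the set of barren grids for which the wall $m_1=2j$ is rich. We claim that it is porous at $\bt=\bt(2je_1)$, with $l=1$, $I=\{d\}$ and $\Theta=B^2$.

Let $y$ be a grid, and suppose that $y^\bt(s_*)$ is close to some $y_*\in E_j$, where $|s_*|\le\frac12$. Suppose that $y^\bt(s)$ is close to a barren grid $y'$, and let $s'$ lie in the same subinterval as $s$. At every cell $\bm$ of the wall, the grids $u(s'-s_*)(y_*)_\bm$ and $y'_\bm$ differ by an affine map within $O(B^{-2})$ of the identity. So the integrand in \eqref{covered}, formed for $y_*$, is at least $1/2$ at $s'-s_*$. Such subintervals therefore make up a proportion at most $4W^{-2\sigma}$, which proves the claim.

By Lemma \ref{porosity}, most samples lie in fewer than $M/2$ of the $E_j$. This contradicts \eqref{rich}.
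\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{ambient}}

By symmetry, we may take the fibre to be $\balp=(x_2,\dots,x_k)$. By periodicity, we may work in $[0,1]^k$.

For Theorem \ref{main}(b), we first remove a null set. Choose $w_0\ge1$ such that $\|\bn\cdot\balp\|\gg|\bn|^{-w_0}$ for all integer vectors $\bn\ne0$, and put $\kappa=1/w_0$. Let $\bt\in\cC_\kappa$. Majorising by Fej\'er kernels, the number of $|n|\le e^{-t_d}$ with $\|nx_i\|\le e^{-t_i}$ for $2\le i\le k$ is
\[
\ll e^{-t_2-\dots-t_k}\sum_{|n_i|\le e^{t_i}}\min(e^{-t_d},\|\bn\cdot\balp\|^{-1})\ll e^{t_1}.
\]
If $\lambda_1(a(\bt)u_\bx\bZ^d)<\eps\le1$, then $\|nx_1\|<\eps e^{-t_1}$ for one such $n\ne0$. This happens for a set of $x_1$ of measure $O(\eps)$. Apply the Borel--Cantelli lemma to the integer points of $\cC_\kappa$. We find that for almost all $x_1$, and every $\nu\in\bN$, there is $m\in\bN$ such that
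\begin{equation}\label{aetame}
\lambda_1(a(\bt)u_\bx\bZ^d)\ge e^{-|\bt|/\nu}/m\qquad(\bt\in\cC_\kappa).
\end{equation}
It suffices to show, for some $C$, that the set of such $x_1$ in $\cE(\balp,C)$ has packing dimension at most $1/2$.

Suppose that one of the three assertions fails. Then there is $\rho>0$ such that, for each $C=\nu\in\bN$, the relevant set has packing dimension greater than $k\rho$. In Theorem \ref{main}(a), the fibre may depend on $\nu$.

Cover this set by subsets indexed by $m\in\bN$. In the $m$th subset we require that, for some $\bgam$, the inequality \eqref{ineq} has no solution $n\ge m$. We also require \eqref{aetame} in the case of Theorem \ref{main}(b), and otherwise that
\[
n\prod_i\|nx_i\|\ge n^{-1/\nu}/m\qquad(n\in\bN).
\]
Here the product is over $1\le i\le k$ for Theorem \ref{ambient}, and over $2\le i\le k$ for Theorem \ref{main}(a).

One of these subsets has upper box dimension greater than $k\rho$, so one of its coordinate projections has upper box dimension greater than $\rho$. We may assume that it is the first. Choose $T\ge\nu m$ and at least $e^{\rho T}$ points $\bx$ of the subset, with $e^{-T}$-separated first coordinates. Choose for each a shift as above, and let $\Omega$ be the resulting family of grids $y(\bx,\bgam)$.

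For $\bt\in\cC$, a non-zero vector of $a(T\bt)u_\bx\bZ^d$ of length less than one comes from an integer $n$ with $0<|n|\le e^{-Tt_d}$. The product of its coordinates is at least $|n|\prod_i\|nx_i\|$ in size. If $t_1=0$ then the same holds with the first coordinate omitted. So, as $\nu\to\infty$, the sequence $(T,\Omega)$ satisfies hypothesis (A), (B) or (C) of Proposition \ref{haar}, for Theorems \ref{ambient}, \ref{main}(b) and \ref{main}(a) respectively.

We obtain a Haar system of grids $a(T\bt_*)y$, with $W=o(T)$ and $T/W\le\nu^{1/k}$. By Proposition \ref{cover}, for some sample and some $|\bt|\le W$, the grid $a(\bt+T\bt_*)y(\bx,\bgam)$ contains a point $v$ with
\[
Q\le v_d\le Q^5,\qquad|v_1\cdots v_d|\le2W^{1-k}.
\]
It comes from a positive integer $n$ with $\log n\asymp T$, and
\[
n(\log n)^{k-1}\|nx_1-\gamma_1\|\cdots\|nx_k-\gamma_k\|\ll(T/W)^{k-1}=o(\nu).
\]
For large $\nu$, this is a solution $n\ge m$ of \eqref{ineq}, contrary to the choice of $\bgam$. Theorems \ref{main} and \ref{ambient} are proved.

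\end{document}
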